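\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{harrismilne}{Harris--Milne}
\newtheorem*{harder}{Harder}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}
\def\Qb{\bar{\mathbb{Q}}}\def\GG{\mathbf{G}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fj{\mathfrak{j}}
\def\fq{\mathfrak{q}}\def\fn{\mathfrak{n}}\def\fs{\mathfrak{s}}
\def\fz{\mathfrak{z}}\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\cE{\mathcal{E}}\def\cJ{\mathcal{J}}\def\cA{\mathcal{A}}
\def\sW{\mathsf{W}}\def\sM{\mathsf{M}}\def\sT{\mathsf{T}}
\def\vf{\varphi}\def\eps{\varepsilon}
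\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Arithmetic of automorphic cohomology]{Arithmetic structures on the
automorphic cohomology of adjoint Mumford-Tate domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We put a canonical Hecke-stable $\Qb$-structure on degree one automorphic
cohomology for compact, non-algebraic quotients of the adjoint Mumford-Tate
domains of orthogonal type and of types $F_4$, $E_6$, $E_7$, $E_8$. It is
defined by Taylor coefficients along Shimura curves. It follows that the
quaternionic automorphic representations of the corresponding anisotropic
groups have algebraic Hecke eigenvalues in every weight, including limits of
discrete series of groups with no Shimura variety.
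\end{abstract}
\maketitle

\section{Introduction}

An arithmetic quotient of a Hermitian symmetric domain is defined over $\Qb$,
and so are its automorphic vector bundles. The Hecke operators preserve the
resulting $\Qb$-structure on coherent cohomology, and therefore have algebraic
eigenvalues. This is how one treats modular forms of weight one, and more
generally nondegenerate limits of discrete series, whose singular
infinitesimal character excludes them from the cohomology of local systems
\cite{BHR}.

For a nonclassical Mumford-Tate domain $D$ \cite{GGK}, the automorphic
cohomology groups $H^q(\Gamma\backslash D,\cE)$ of Griffiths and Schmid
\cite{GS} still carry Hecke operators, and limits of discrete series still
contribute to them. But $\Gamma\backslash D$ is not an algebraic variety
\cite{CT,GRT}. Carayol proposed to look for a $\Qb$-structure nonetheless. For
$U(2,1)$ he attached to a class of degree one a sequence of coefficients in
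$H^1$ of negative line bundles on CM elliptic curves at the boundary. He showed
that a large space of classes, coming from Picard modular forms, is spanned by
those with algebraic coefficients \cite{C}. Kerr and Pearlstein \cite{KP}
constructed boundary components for all Mumford-Tate domains with this program
as one motivation. Its goal is the algebraicity of Hecke eigenvalues that
cannot be found in the coherent cohomology of a Shimura variety.

This paper reaches that goal in degree one for compact quotients of adjoint
domains. A compact quotient has no boundary components, and Shimura curves
take their place. We prove that any compatible family of cohomology classes on
the infinitesimal neighborhoods of the Shimura subvarieties of
$\Gamma\backslash D$ has the same coefficients as a global class.
Compatibility is an algebraic condition, so the $\Qb$-structure follows.

The closest earlier result is due to Pollack \cite{Po}. For $\QQ$-groups of
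type $F_4$ or $E_n$ of rational rank four, he proved that the cuspidal
quaternionic modular forms of scalar weight are spanned by those with algebraic
Fourier coefficients. We take from him the strategy of deducing algebraicity
from an automatic convergence theorem; such theorems go back to work on formal
Fourier--Jacobi series, cf.\ \cite{BR}. His proof rests on rational parabolic
subgroups, and the groups considered here have none. We also allow all
vector-valued weights. Testing rationality by restriction to Shimura
subvarieties is an idea of Harris \cite{H2}, see also \cite{HL}. There the
ambient space is a Shimura variety, so the rational structure is known to
exist beforehand.

\section*{Summary of Results}

Let $F\neq\QQ$ be a totally real field, $v_0$ a real place, and $E$ a totally
imaginary quadratic extension of $F$, embedded in $\CC$ above $v_0$. Let $\GG$
be a simply connected, absolutely simple $F$-group which is compact at the real
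places other than $v_0$. Put $G=\GG(F_{v_0})$, and assume one of the following:
\begin{itemize}
\item[(O)] $\GG=Spin(V)$, with $V$ of signature $(4,r)$ at $v_0$ and $r\geq3$;
\item[(X)] $G$ is of type $F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$ or $E_{8(-24)}$,
and $\GG$ splits over $E$.
\end{itemize}
For $F_4$, $E_7$ and $E_8$ a suitable $E$ always exists. By Margulis'
arithmeticity theorem, every cocompact lattice in these three real groups is
commensurable with an arithmetic subgroup of such a $\GG$.

Let $D$ be the adjoint domain of $G$, that is, the twistor space of the
quaternionic symmetric space $G/K$. In case (O) it is a period domain with
Hodge numbers $(2,r,2)$. Let $\Gamma\leq\GG(F)$ be a neat congruence subgroup.
Let $\cE$ be an irreducible homogeneous holomorphic vector bundle whose
restriction to the fibers $\mathbb{P}^1$ of $D\to G/K$ is a sum of copies of
$\mathcal{O}(-n-2)$, where $n\geq1$. We allow $\cE$ to be twisted by any
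irreducible representation $\rho$ of $\prod_{v\neq v_0}\GG(F_v)$.

A class $\xi\in H^1(\Gamma\backslash D,\cE)$ has Taylor coefficients
$\mathbf{c}_m(\xi,C)\in H^1(C,\cE_m)$ along certain Shimura curves $C$
(Definition \ref{def coeff}). The $\cE_m$ are automorphic bundles on $C$, so
these spaces have canonical $\Qb$-structures.

\begin{thmA}
There is an $m_0$, depending only on $G$ and $\cE$, such that the classes for
which all $\mathbf{c}_m(\xi,C)$ with $m\geq m_0$ are defined over $\Qb$ form a
$\Qb$-structure on $H^1(\Gamma\backslash D,\cE)$. This structure is stable
under the Hecke operators. To test whether a class belongs to it, one
$m\geq m_0$ and the Hecke translates of one curve suffice.
\end{thmA}

Write $K_\gamma\cong SU(2)$ for the factor of $K$ which acts on the fibers of
$D\to G/K$.

\begin{thmB}
Let $\pi=\pi_\infty\otimes\pi_f$ be an automorphic representation of $\GG$ such
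that $\pi_{v_0}$ has no nonzero $K_\gamma$-fixed vector. Then $\pi_f$ has a
model over $\Qb$. In particular, its Hecke eigenvalues are algebraic.
\end{thmB}

The hypothesis holds for the quaternionic discrete series, for their limits,
and for their unitary continuations \cite{GW}. Nothing is assumed about
regularity, temperedness or the finite places. No form of $F_4$ or $E_8$ has a
Shimura variety, and to our knowledge Theorem B is new in singular weight for
all the groups in (X). Theorem A is new in regular weight as well.

\section*{Adjoint Domains}

Gothic letters denote complexified Lie algebras. The group $G$ has a compact
Cartan subgroup and a long root $\gamma$ such that $\Ad\gamma^\vee(-1)$ is a
Cartan involution. The coroot $h_\gamma$ grades
\[
\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,\qquad
\dim\fg_{\pm2}=1 .
\]
This is the Hodge decomposition of $\vf_0(z)=\gamma^\vee(z)^2$, and
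$D=G.\vf_0=G/L$. The algebra $\fg_0$ has center $\CC h_\gamma$ and acts
irreducibly on $\fg_1$. Put $\fq=\fg_0\oplus\fg_1\oplus\fg_2$.

Fix a long root $\alpha$ in $\fg_1$ and put $\delta=\gamma-\alpha$. These roots
give a subgroup $SU(2,1)$. In its Lie algebra $\mathfrak{sl}_3$ we take
$e_\alpha=E_{12}$, $e_\delta=E_{23}$, $e_\gamma=E_{13}$, with transposes
$f_\alpha,f_\delta,f_\gamma$, and $h_\beta=[e_\beta,f_\beta]$. We write
\begin{itemize}
\item $S\cong SU(1,1)$ for the subgroup attached to $\alpha$, and
$\Delta=S.\vf_0$;
\item $Z$ for the connected centralizer of $S$ in $G$, and $L_0$ for the
centralizer of $S$ in $L$;
\item $\cA$ for the smooth functions $y$ on $G$ with $y(xg)=\rho(x)y(g)$ for
$x\in\Gamma$, on which $\fg$ acts by right derivatives.
\end{itemize}
If $y$ is such a function of weight $\mu$ (class $C^2$ is enough), integration
by parts on the compact space $\Gamma\backslash G$ gives
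\begin{equation}\label{parts}
\|e_\beta y\|^2-\|f_\beta y\|^2=
\begin{cases}\phantom{-}\mu(h_\beta)\|y\|^2,&\beta=\alpha,\delta,\\
-\mu(h_\gamma)\|y\|^2,&\beta=\gamma.\end{cases}
\end{equation}

Leaving aside the twist by $\rho$, let $\sW$ be the $L$-module dual to the
fiber of $\cE$. Then $h_\gamma$ acts on $\sW$ by $-n-2$. A holomorphic section
$\phi$ of $\cE$ is a $(\fq,L)$-map from $\sW$ to functions on $G$, and it
extends to a $\fg$-map on
\[
\sM:=U(\fg)\otimes_{U(\fq)}\sW .
\]
Its $m$-jet is its restriction to $\sM_m:=U_m(\fg)\sW$. Thus the jet bundle
$\cJ^m$ of $\cE$ is the homogeneous bundle dual to $\sM_m$, twisted by $\rho$.
We fix a $\Qb$-model of $\cE$ as an equivariant bundle on the compact dual
$\check D$. It is unique up to isomorphism.

Let $\sW^+$ be the top eigenspace of $h_\alpha$ on $\sW$. It is killed by
\[
\fn:=\{X\in\fg_0\mid[h_\alpha,X]=X\}.
\]
Write $-n_\alpha-1$ and $-n_\delta-1$ for the eigenvalues of $h_\alpha$ and
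$h_\delta$ on $\sW^+$. Then $n_\alpha+n_\delta=n$. Since
$h_\alpha-\frac12h_\gamma$ has trace zero on $\sW$, we have
$n_\delta\geq n/2>0$.

\section*{Canonical Models and Rational Points}

We use two theorems from the literature throughout.

\begin{harrismilne}\cite{H1}, \cite[III.4--5]{Mi}
Consider Shimura data of trivial weight whose center is compact at infinity.
Each connected component of the Shimura variety at neat level has a canonical
model over $\Qb$. So does the automorphic bundle attached to any equivariant
vector bundle on the compact dual defined over $\Qb$. These models are
compatible with morphisms of Shimura data, with change of level, with
equivariant bundle maps defined over $\Qb$, and with the formation of jet
bundles.
\end{harrismilne}

\begin{harder}\cite[Satz 4.3.3]{Hd}
A variety of parabolic subgroups of a semisimple group over a number field has
a rational point if it has a point over every completion.
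\end{harder}

Together with the $p$-adic tables in \cite{Ti}, the second theorem gives the
following over a totally imaginary field. Groups of type $F_4$ and $E_8$ are
split. A group of type $E_7$ is split once its Tits algebra is. Every group of
type $D_4$ has a rational parabolic subgroup attached to the central node.

\section*{Concluding remarks}

Sections 3--5 show that the periods of a compatible family, defined at first on
a dense subset of $G$, extend continuously to $G$. Section 6 recovers a
cohomology class from them. We use real approximation without comment: the
rational points of a connected linear group are dense in its real points.

The method has limits. It gives $\Qb$ and not a number field, and it needs
$\Gamma$ to be cocompact. It does not reach $G_2$, or the totally degenerate
limits of discrete series which first motivated Carayol; see Example
\ref{ex rank two}.

\section{Shimura subvarieties and coefficients}

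Call a connected Mumford-Tate subdomain $D'\subset D$ \emph{special} if the
Hodge structure on the Lie algebra of its generic Mumford-Tate group
$\mathbf{M}'\leq\mathrm{Res}_{F/\QQ}\GG$ has level at most two. Put
$\Gamma'=\Gamma\cap\mathbf{M}'(\RR)^+$. Then $Y=\Gamma'\backslash D'$ is a
component of a projective Shimura variety, and $\cJ^m|_Y$ is an automorphic
bundle. A connected component of an intersection of special subdomains is
special.

\begin{defn}
A \emph{compatible system} $\eta$ consists of classes
$\eta_{Y,m}\in H^1(Y,\cJ^m)$, for all special $D'$ and all $m\geq0$, such that:

(i) they are compatible with inclusions of special subdomains and with
translation by $\Gamma$;

(ii) the natural bundle map $\cJ^{m+1}|_Y\to J^1_Y(\cJ^m|_Y)$ sends
$\eta_{Y,m+1}$ to the $1$-jet of $\eta_{Y,m}$.
\end{defn}

The jets of a class in $H^1(\Gamma\backslash D,\cE)$ restrict to a compatible
system. By Harris--Milne, $Aut(\CC/\Qb)$ acts on each $H^1(Y,\cJ^m)$ and takes
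compatible systems to compatible systems.

Set
\[
\Omega:=\{g\in G\mid\text{the line }\CC\Ad(g)e_\alpha
\text{ is defined over }E\}.
\]
This set is stable under $\GG(F)$ on the left, and under $Z$ and $L_0$ on the
right. For $g\in\Omega$, the line and its conjugate generate $\Ad(g)\fs$. Hence
$gSg^{-1}$ and $gZg^{-1}$ are defined over $F$.

\begin{defn}\label{def coeff}
A \emph{test curve} is a Shimura curve $C=\Gamma'\backslash g\Delta$, where
$g\in\Omega$ and $g\Delta$ is special. The top eigenspace of $h_\alpha$ on
$\sM_m$ is $f_\delta^m\sW^+$. It defines a quotient $\cE_m$ of $\cJ^m|_C$ over
$\Qb$. The \emph{coefficient} $\mathbf{c}_m(\eta,C)\in H^1(C,\cE_m)$ is the
image of $\eta_{C,m}$.
\end{defn}

Lemma \ref{dense} will show that $\Omega\neq\emptyset$. Test curves then exist,
because the Hermitian domain of $gZg^{-1}$ has CM points. Here is the main
result.

\begin{thm}\label{main}
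There is an $m_0$ with the following properties.

\emph{(A)} Let $\xi\in H^1(\Gamma\backslash D,\cE)$ and $m\geq m_0$. If
$\mathbf{c}_m(\xi,C)=0$ for all $\GG(F)$-translates $C$ of one test curve, then
$\xi=0$.

\emph{(B)} For every compatible system $\eta$ there is a class $\xi$ such that
$\mathbf{c}_m(\xi,C)=\mathbf{c}_m(\eta,C)$ for all $m\geq m_0$ and all test
curves $C$.
\end{thm}

\begin{proof}[Proof of Theorems A and B, assuming Theorem \ref{main}]
By (A), the finite-dimensional space $H^1(\Gamma\backslash D,\cE)$ embeds in
$\prod_{C,\,m\geq m_0}H^1(C,\cE_m)$. By (B), its image is stable under
$Aut(\CC/\Qb)$, and so is spanned by its $\Qb$-points. Suppose the coefficients
of $\xi$ named in (A) are algebraic. Applying (A) to $\xi^\sigma-\xi$ shows
that $\xi$ is fixed by every $\sigma\in Aut(\CC/\Qb)$. On a finite cover, a
Hecke operator sends $\xi$ to a sum of $\GG(F)$-translates of $\xi$.
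Translation permutes the test curves and respects canonical models. This proves
Theorem A.

Given $\pi$ as in Theorem B, let $n\geq1$ be minimal such that
$\mathrm{Sym}^n$ occurs in $\pi_{v_0}|_{K_\gamma}$. Choose an irreducible
$L$-module of lowest weight vectors of this type, and call it
$\sW\otimes\fg_2$. Since $\mathrm{Sym}^{n-1}$ does not occur, $\fg_1$ maps this
module into the image of $e_\gamma$. Take $\Gamma$ to be the intersection of
$\GG(F)$ with a neat compact open subgroup $K_f$ such that
$\pi_f^{K_f}\neq0$. By strong approximation and Lemma \ref{penrose} below, the
simple Hecke module $\pi_f^{K_f}$ embeds in $H^1(\Gamma\backslash D,\cE)$ for a
suitable $\rho$. By Theorem A it is defined over $\Qb$, and therefore so is
$\pi_f$.
\end{proof}

\section{Some lemmas}

Fix a compatible system $\eta$. The map $z\mapsto\exp(zf_\alpha)$ identifies
the unit disc with $\Delta\subset\check D$ and trivializes the homogeneous
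bundles there. Let $\sM^{\geq k}$ be the sum of the eigenspaces of $h_\alpha$
on $\sM$ with eigenvalue at least $k$. For $s\in S$ write
$s=\exp(zf_\alpha)b$. Then $|s_{11}|^{-2}=1-|z|^2$ and
$b^{-1}=\exp(ce_\alpha)\,s_{11}^{-h_\alpha}$ with $|c|<1$. So for
$t\in\sM^{\geq k}[z]$, the invariant norm of $t(z)\,dz$ is
\begin{equation}\label{decay}
O\big((1-|z|^2)^{1+k/2}\big).
\end{equation}
The hyperbolic area form grows like $(1-|z|^2)^{-2}$, and the norm of $\Ad(s)$
like $(1-|z|^2)^{-1}$.

\begin{defn}
Let $t\in\sM^{\geq4}[z]$, and suppose that $g\Delta$ lies in a special
subdomain. Take $m$ large, and let $\omega$ be a Dolbeault representative of
$\eta_{Y,m}$ on the corresponding $Y$. The \emph{period} of $\eta$ is
\[
P_t(g):=\int_\Delta\langle g^*\omega,t(z)\rangle\wedge dz .
\]
\end{defn}

Forms on the compact variety $Y$ are bounded. So by \eqref{decay} and Stokes'
theorem, the integral converges and does not depend on $\omega$. By
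compatibility it does not depend on $Y$ or $m$. We have
\begin{equation}\label{equiv}
P_t(xgl)=\rho(x)P_{lt}(g)\qquad(x\in\Gamma,\ l\in L_0).
\end{equation}
Define an action of $\fg$ on $\sM[z]$, and an operator $\nabla$, by
\[
X*t:=(e^{-z\ad f_\alpha}X)\,t,\qquad\nabla t:=\partial_zt+f_\alpha t .
\]
Both send $\sM^{\geq k}[z]$ into $\sM^{\geq k-2}[z]$.

Call a connected reductive subgroup $H\leq G$ \emph{horizontal} if it contains
$S$ and the image of $\vf_0$, and $\fh\cap\fg_{\pm2}=0$. Let $\Omega_H$ be the
set of $g$ for which $\Ad(g)\fh$ comes from an $F$-subgroup of $\GG$. For such
$g$ the subdomain $gH.\vf_0$ is special, its group $\Gamma'$ is a cocompact
lattice in $gHg^{-1}$, and the periods are defined on all of $gH$. For example
$SZ$ is horizontal, and $\Omega\subset\Omega_{SZ}$.

\begin{lem}\label{deriv}
Let $H$ be horizontal, $g\in\Omega_H$ and $t\in\sM^{\geq6}[z]$. On $gH$ we have
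$P_{\nabla t}=0$, and $XP_t=P_{X*t}$ for $X\in\fh$.
\end{lem}

\begin{proof}
For a local holomorphic section $\phi$ of $\cE$, the function
$\langle j^m\phi,t\rangle$ on $\Delta$ is the value of $\phi(t(z))$ at
$\exp(zf_\alpha)$. Differentiating in $z$ replaces $t$ by $\nabla t$.
Differentiating the pullback of $\phi$ by $\exp(\eps X)$ replaces $t$ by $X*t$.
Both operations are first order holomorphic differential operators along
$H.\vf_0$, applied to $j^m\phi$. By condition (ii), we may compute
$P_{\nabla t}$ and $P_{X*t}$ by applying these operators to $g^*\omega$. The
first gives the integral of an exact form. The second gives $XP_t$, apart from
the Lie derivative along the $(0,1)$-part of $X$, which is
$\bar\partial$-exact. Each operator costs at most a factor $(1-|z|^2)^{-1}$, so
all boundary terms vanish by \eqref{decay}.
\end{proof}

Now fix a finite-dimensional $L_0$-stable subspace
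$\sT\subset\sM^{\geq4}[z]$. We view $P=(P_t)_{t\in\sT}$ as one vector-valued
function, with an $L_0$-invariant norm. The point of the next lemma is that its
constants do not depend on the Shimura variety.

\begin{lem}\label{lip}
Let $H$ be horizontal.

(i) There is a constant $c$ such that, for all $g\in\Omega_H$ and $h\in H$,
\[
|P(gh)-P(g)|\leq c\,\dist(h,1)\,\sup\nolimits_{gH}|P| .
\]

(ii) Let $H^\flat$ be a normal subgroup of $H$ which centralizes $S$ and is
locally isomorphic to $SL_2(\RR)$. The functions $h\mapsto P(gh)$ on $H^\flat$,
for $g\in\Omega_H$, are all killed by one elliptic operator with analytic
coefficients.
\end{lem}

\begin{proof}
The group $K_H=H\cap L$ is maximal compact in $H$. Writing $L^2$ for the square
integrable $\rho$-equivariant functions on $\Gamma'\backslash gH$, we have
\[
H^1(Y,\cJ^m)=\bigoplus_\sigma\Hom_H(\sigma,L^2)\otimes
H^1(\fq\cap\fh,K_H;\sigma\otimes\sM_m^\vee).
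\]
Here $\sigma$ runs over the irreducible unitary representations of $H$, and
cohomology is taken with $K_H$-finite vectors. (For irreducible bundles this is
harmonic theory, and the five lemma gives the general case.) By \cite{CO} only
finitely many infinitesimal characters contribute, and so only finitely many
$\sigma$. Hence there is a finite list of cocycles $\omega_i$, with values in
representations $\sigma_i$ and independent of $g$, such that $\eta_{Y,m}$ is
represented by $\sum_i\Phi_i\circ\omega_i$ for some
$\Phi_i\in\Hom_H(\sigma_i,L^2)$. On $gH$ we get
\begin{equation}\label{spectral}
P=\sum_i\Phi_i(v_i),\qquad
v_i=\int_S\sigma_i(s)y_i(s)\,ds\ \in\ \sigma_i\otimes\sT^\vee .
\end{equation}
The $y_i(s)$ lie in a fixed finite-dimensional space of $K_H$-finite vectors,
and are $O((1-|z|^2)^3)$ by \eqref{decay}.

Change basis among the cocycles, and drop those with $v_i=0$. We may then
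assume that the $v_i$ belonging to each $\sigma$ are linearly independent. By
Schur's lemma, the components of $(v_i)_i$ generate a dense
$C_c(H)$-submodule of $\bigoplus_i\sigma_i$. This submodule is stable under the
$K_H$-isotypic projections, which have finite rank. So it contains every
$K_H$-finite vector. Thus, for $K_H$-finite $y\in\sigma_i$, the function
$\Phi_i(y)$ is a sum of convolutions of components of $P$ with fixed elements
of $C_c(H)$. This gives
\[
\sup|\Phi_i(y)|\leq c_y\sup\nolimits_{gH}|P| .
\]
Differentiating \eqref{spectral} along $X\in\fh$ replaces $y_i(s)$ by
$(\Ad(s^{-1})X)y_i(s)$, which is still integrable. This proves (i).

Each $v_i$ is an eigenvector for the Casimir element of $H^\flat$, and is
finite under $H^\flat\cap L$. So a fixed nonzero polynomial in the Laplacian of
$H^\flat$ kills every $v_i$. This proves (ii).
\end{proof}

\begin{lem}\label{dense}
Let $J\leq G$ be a connected simple subgroup containing $S$ and $K_\gamma$.
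Suppose $gJg^{-1}$ is defined over $F$, and is either split over $E$, or of
type $D_4$, or isogenous to the orthogonal group of a form in at least seven
variables. Then $\Omega\cap gJ$ is dense in $gJ$.
\end{lem}

\begin{proof}
The variety of long root lines in $\Ad(g)\fj$ has an $E$-point. This is clear
in the split case, and was recalled in \S1 for $D_4$. In the orthogonal case it
holds because the form has Witt index at least two over $E$. Such a variety is
rational, so its $E$-points are dense in its complex points. Finally the
$J$-orbit of $\CC e_\alpha$ is open, since the stabilizer of this line is
opposite to its complex conjugate.
\end{proof}

The next two sections prove the following.

\begin{thm}\label{cont}
For $t\in\sM^{\geq4}[z]$, the restriction of $P_t$ to $\Omega$ extends
continuously to $G$. There is a $k_0$ such that, for $t\in\sM^{\geq k_0}[z]$,
the extensions satisfy $P_{\nabla t}=0$ and $XP_t=P_{X*t}$ for all $X\in\fg$.
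\end{thm}

The proof is an induction over simple subgroups $J$ containing $S$ and
$K_\gamma$. In case (O) we only need $J=G$. In case (X) we use a chain of types
$B_4\subset F_4\subset E_6\subset E_7\subset E_8$, ending at $G$. Let
$\Omega_J$ be the set of $g$ such that $gJg^{-1}$ is defined over $F$ and, if
$J$ is exceptional, split over $E$. The inductive statement is:

\medskip
\noindent$(\mathrm{C}_J)$\quad\emph{There is a function $\varpi$, tending to
$0$ at $0$, such that for every $g\in\Omega_J$ the restriction of $P$ to
$\Omega\cap gJ$ has a continuous extension $P^J$ to $gJ$, and}
\[
|P^J(gj)-P^J(g)|\leq\varpi(\dist(j,1))\,\sup\nolimits_{gJ}|P^J|\qquad(j\in J).
\]

\section{Orthogonal groups}

\begin{prop}\label{orth}
$(\mathrm{C}_J)$ holds for $J=G$ in case (O), and for $J$ of type $B_4$ in case
(X).
\end{prop}

After conjugating we may take $g=1$, so that $J=Spin(V)(F_{v_0})$. We work
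inside $J$, with the lattice $\Gamma\cap J$. The subspace of $V_{v_0}$ fixed by
$S$ is a real Hodge substructure of signature $(2,r-2)$. Let $U_0$ be its
positive plane, let $\mathbf{v}$ be a unit vector of type $(0,0)$ in it, and
put $U_0'=U_0\oplus\RR\mathbf{v}$. The connected stabilizers $H_1$ of $U_0$ and
$H_2$ of $U_0'$ are horizontal. Up to isogeny,
\[
H_1=SO(2)\times SO(2,r),\qquad H_2=SO(2,1)\times SO(2,r-1).
\]
Let $H^\flat$ be the first factor of $H_2$. Let $\Omega_1$ (resp.\ $\Omega_2$)
be the set of $g\in J$ with $gU_0$ (resp.\ $gU_0'$) defined over $F$.

Fix a $\Gamma$-stable $\mathcal{O}_F$-lattice $\Lambda\subset V$. Given $g$,
put on $V_{v_0}$ the Hodge norm of $g.\vf_0$, and on the other real completions
their definite norms. Write $|u|=\max_{v|\infty}|u|_v$. By cocompactness, the
covering radius of $\Lambda$ is bounded above, and its shortest vector is
bounded below, uniformly in $g$. For a nondegenerate subspace $U\subset V$ with
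basis $u_i$, set $u=\bigwedge u_i$ and define
\[
\hgt(U)^{[F:\QQ]}=\prod_{v|\infty}|q(u)|_v^{1/2}\prod_{v\nmid\infty}\|u\|_v .
\]
Here $q(u)$ is the Gram determinant, and $\|\cdot\|_v$ is the norm defined by
$\Lambda$. This height is $\Gamma$-invariant. If the $u_i$ lie in $\Lambda$,
then $\hgt(U)\leq\prod|u_i|$.

When $U=gU_0$ or $gU_0'$, it is the usual height for the norms attached to $g$.
So by Northcott's theorem there are finitely many such $U$ of bounded height
modulo $\Gamma$. By Minkowski's second theorem \cite{BV}, such a $U$ has a
\emph{reduced basis}, meaning one in $\Lambda$ with $|u_1|\leq|u_2|\leq\cdots$
and $\prod|u_i|=O(\hgt U)$. For this basis $|u|_v\asymp\hgt(U)$ at every real
place, because $\prod_{v|\infty}|u|_v\geq\hgt(U)^{[F:\QQ]}$.

Let $\Sigma_1(R)$ be the maximum of $|P(g)|$ over $g\in\Omega_1$ with
$\hgt(gU_0)\leq R$. Define $\Sigma_2(R)$ in the same way from $\Omega_2$ and
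$U_0'$. Both are finite.

\begin{proof}[Proof of Proposition \ref{orth}]
\emph{Step 1: $\Sigma_1(R)\leq2\Sigma_2(c_1R)$ for some $c_1$.} Let
$g\in\Omega_1$ and $U=gU_0$, and let $\eps>0$ be small. Suppose
$\lambda\in\Lambda$ is within $O(1)$ of $\eps^{-1}g\mathbf{v}$ at $v_0$, and is
$O(1)$ at the other real places. Then there is an $h\in H_1$ with
\begin{equation}\label{move}
\begin{gathered}
U':=U+F\lambda=ghU_0',\\
\dist(h,1)=O(\eps),\qquad\hgt(U')=O(\eps^{-1}\hgt U).
\end{gathered}
\end{equation}
Take $g$ attaining $\Sigma_1(R)$, take $\eps$ to be a small constant, and apply
Lemma \ref{lip}(i).

\emph{Step 2: $\Sigma_2(R)=O(1+\Sigma_1(R/c))$ for each fixed $c>0$.} Suppose
not. Then there are $g_j\in\Omega_2$, maximizing $|P|$ on $g_jH_2$, such that
\[
R_j:=\hgt(g_jU_0')\to\infty,\qquad\Sigma_1(R_j/c)=o(|P(g_j)|).
\]
By Lemma \ref{lip}, a subsequence of the functions $P(g_jh)/|P(g_j)|$ on
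$H^\flat$ converges locally uniformly to a real-analytic function $\psi$ with
$|\psi(1)|=1$. We show that $\psi=0$.

Identify $g_jU_0'$ with $U_0'$ at $v_0$. Its positive planes are the positive
lines in the Lorentzian space $\bigwedge^2U_0'$, and $H^\flat$ is a circle
bundle over the hyperbolic plane that they form. Choose a reduced basis
$u_1,u_2,u_3$ of $g_jU_0'$, and let $\Lambda_j$ be the $\mathcal{O}_F$-span of
the three vectors $u_i\wedge u_l/R_j$. These vectors are bounded, so
$\Lambda_j$ has bounded covering radius. The vector $x_j=u_1\wedge u_2/R_j$ is
$O(|u_3|^{-1})$ and tends to zero. We may assume that its direction at $v_0$
tends to a line $\ell$.

Call $y\in\bigwedge^2U_0'$ a \emph{limit vector} if, along a subsequence, it is
the limit at $v_0$ of elements of $\Lambda_j$ which stay below a fixed large
bound at the other places. Every ball of some fixed radius contains a limit
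vector. If $y$ is a limit vector then so is each point of $y+\ell$, since
$\mathcal{O}_Fx_j$ has covering radius $O(|x_j|)$ in $(F\otimes\RR)x_j$.

An element $y_j\in\Lambda_j$ defines a rational plane of height at most
\[
R_j\prod_{v|\infty}|q(y_j)|_v^{1/(2[F:\QQ])}.
\]
So a positive limit vector $y$ with $q(y)$ small enough is a limit of rational
planes of height at most $R_j/c$. Hence $\psi$ vanishes above it.

Now let $y\notin\ell$ be any positive limit vector. The plane spanned by $y$
and $\ell$ has two null lines, so $y+\ell$ meets the null cone. Therefore
$\psi$ vanishes above an open arc of the geodesic defined by this plane. By
analyticity it vanishes above the whole geodesic, and in particular above $y$.
The directions of such $y$ are dense, so $\psi=0$. This is a contradiction.

\emph{Step 3: $\Sigma_1$ and $\Sigma_2$ are bounded.} Put $\Sigma=1+\Sigma_1$.
Steps 1 and 2 give $\Sigma(R)=O(\Sigma(R/2))$. Hence there is an $A>0$ with
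\[
\Sigma_2(xR)=O(x^A\Sigma(R))\qquad(x\geq1).
\]
Let $R$ be large and $g\in\Omega_1$, and suppose $U=gU_0$ has
$R/2<\hgt(U)\leq R$. Choose a reduced basis $u_1,u_2$ of $U$, so that
$|u_2|\geq(R/2)^{1/2}$. Fix a large integer $p$, and put
$\eps=R^{-1/(2A+4)}$. We may choose $\lambda$ in \eqref{move} congruent to
$u_2$ modulo $p\Lambda$. The plane
\[
\tilde U:=\langle u_1,\ (u_2-\lambda)/p\rangle\subset U'
\]
has height at most $2|u_1||u_2|/p$. This is at most $R/2$ if $p$ is large in
terms of Minkowski's constant. The distance from $\tilde U$ to $U$ at $v_0$ is
$O(|\lambda|/|u_2|)$. So $\tilde U=ghh'U_0$, where $h'\in H^\flat$ and
$\dist(h',1)=O(\eps^{-1}R^{-1/2})$. Apply Lemma \ref{lip}(i) to $H_1$ and then
to $H_2$:
\[
|P(g)|\leq\Sigma_1(R/2)+O(\eps)\Sigma(R)+O(\eps^{-1-A}R^{-1/2})\Sigma(R).
\]
Since $\eps^{-1-A}R^{-1/2}=\eps$, we obtain
\[
\Sigma(R)\leq\big(1+O(R^{-1/(2A+4)})\big)\,\Sigma(R/2).
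\]
The product of these factors over $R=2^i$ converges. So $\Sigma$ is bounded,
and by Step 2 so is $\Sigma_2$.

\emph{Step 4: continuity.} Let $g,g'\in\Omega_1$ be at distance $\eps$. Choose
rational bases $u_1,u_2$ of $gU_0$ and $u_1',u_2'$ of $g'U_0$ which, at $v_0$,
are within $O(\eps)$ of one orthonormal basis of $gU_0$. Choose $\lambda\in V$
within $\eps$ of $\eps^{1/2}g\mathbf{v}$. In the chain
\[
\langle u_1,u_2\rangle,\ \langle u_1+\lambda,u_2\rangle,\
\langle u_1',u_2\rangle,\ \langle u_1',u_2+\lambda\rangle,\
\langle u_1',u_2'\rangle,
\]
consecutive planes span rational $3$-spaces within $O(\eps^{1/2})$ of $gU_0'$.
So we can pass from $g$ to $g'$ in nine steps of size $O(\eps^{1/2})$, each
inside a coset of $H_1$ in $\Omega_1$ or of $H_2$ in $\Omega_2$. By Lemma
\ref{lip}(i),
\[
|P(g)-P(g')|=O(\eps^{1/2})\sup\nolimits_{\Omega_1\cup\Omega_2}|P|,
\]
with a constant that depends only on the real group $J$ and on $\sT$. The set
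$\Omega_1$ is dense in $J$, and in each coset of $H_2$ in $\Omega_2$. So
$P|_{\Omega_1\cup\Omega_2}$ has a continuous extension with the required
modulus.

It remains to compare this extension with $P$ at a point $g\in\Omega\cap J$.
The fixed space of $gSg^{-1}$ is rational and contains $gU_0$. So $g$ is a
limit of points of $\Omega_1\cap gZ$, and $P$ is continuous on $gSZ$. Hence the
two agree at $g$.
\end{proof}

\section{Exceptional groups}

No heights are needed for the remaining steps of the induction. Two generic
conjugates of one group in the chain already meet in a subgroup large enough to
contain $S$.

Let $J'\leq G$ be exceptional and contain $S$ and $K_\gamma$. Let $\fm$ be the
centralizer of $K_\gamma$ in $\fj'$; it is the Lie algebra of a compact
subgroup of $L$. Take an involution $\iota$ of the compact form of $\fj'$ whose
fixed algebra $\tilde\fj$ is as in the table. Let $\fj$ be the first simple
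factor of $\tilde\fj$. Its long roots are long in $\fj'$, so we may assume that
$J$ contains $K_\gamma$. Then $\iota$ commutes with the Cartan involution and
acts on $J'$.
\[
\begin{array}{c|c|c|c|c|c}
\fj' & \tilde\fj & \fm & \fm^\iota & \text{rank} & \fj_0\\ \hline
F_4 & B_4 & C_3 & C_2+A_1 & 1 & B_3\\
E_6 & F_4 & A_5 & C_3 & 2 & D_4\\
E_7 & E_6+\CC & D_6 & A_5+\CC & 3 & D_4\\
E_8 & E_7+A_1 & E_7 & D_6+A_1 & 4 & D_4
\end{array}
\]
The symmetric pairs $(\fj',\tilde\fj)$ and $(\fm,\fm^\iota)$ have the same
rank, shown in the fifth column \cite[Ch.~X]{He}. So there is a compact torus
$A\leq L$ whose Lie algebra $\fa\subset\fm$ is a Cartan subspace for both. The
centralizer $\fj_0$ of $\fa$ in $\tilde\fj$ is read off from the Satake diagram
and appears in the last column. The group $J_0$ contains $K_\gamma$ as a long
root subgroup, so $\fj_0$ has a long root in degree one. The group $L\cap J'$
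is transitive on the long root lines in $\fj'\cap\fg_1$. After conjugating by
it we have
\[
S\leq J_0\leq J,\qquad A\leq L_0 .
\]
Also $\tilde J$ is the product of $J$ with a subgroup of $L_0$.

For $a$ in a dense open subset $A^{reg}$ of $A$, the restricted root
decomposition gives
\begin{equation}\label{transverse}
\tilde\fj\cap\Ad(a)\tilde\fj=\fj_0,\qquad
\tilde\fj+\fa+\Ad(a)\tilde\fj=\fj' .
\end{equation}
Starting from $J'=G$ and repeating this construction produces the chain.

\begin{lem}\label{approx}
Every $g\in\Omega\cap\Omega_{J'}$ is a limit of points $g\zeta\in\Omega_J$ with
$\zeta\in Z\cap J'$.
\end{lem}

\begin{proof}
Take $g=1$, and let $Z'$ be the connected centralizer of $S$ in $J'$. Suppose
first that $J'$ is not of type $E_6$. Then $\tilde\fj$ contains a compact
Cartan subalgebra of $\fj'$ containing $h_\alpha$. Extend it to a Borel
subalgebra $\fb$ with highest root $\alpha$. The Borel subalgebras normalizing
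$\CC e_\alpha$ form a flag variety which is split over $E$, and the $Z'$-orbit
of $\fb$ is open in it. So $\Ad(\zeta)\fb$ is defined over $E$ for some
$\zeta\in Z'$ arbitrarily close to $1$. The Cartan subalgebra
$\Ad(\zeta)(\fb\cap\bar\fb)$ and its root spaces are then defined over $E$, and
complex conjugation exchanges opposite roots. As $\fj$ is generated by root
spaces, $\zeta\in\Omega_J$.

Now let $J'$ be of type $E_6$. Then $Z'$ is of type $A_5$ and splits over $E$.
So it is isogenous to $SU(\mathbf{h})$, for a Hermitian form $\mathbf{h}$ on
$E^6$ of signature $(3,3)$ at $v_0$. We may scale $\mathbf{h}$ to be positive
at the other real places. By Landherr's classification,
$\mathbf{h}\cong\langle1,1,1,c,c,c\rangle$ with $c=\det\mathbf{h}$. The
centralizer of the semilinear map $(x,y)\mapsto(-c\bar y,\bar x)$ of
$E^3\oplus E^3$ is an $F$-subgroup of type $C_3$. It equals $Sp_6(\RR)$ at
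$v_0$, because $c<0$ there.

The connected centralizer of $S$ in $J$ is also $Sp_6(\RR)$, and any two such
subgroups of $SU(3,3)$ are conjugate. So conjugation by some $\zeta\in Z'$
makes it rational, and by real approximation $\zeta$ can be taken close to $1$.
Under $\fs\oplus\mathfrak{sp}_6$ we have
\[
\fj=(3,1)+(1,21)+(2,14'),\qquad\fj'/\fj=(1,14)+(2,6).
\]
Each isotypic component is Galois stable, so $\Ad(\zeta)\fj$ is defined over
$F$. Being of type $F_4$, it splits over $E$.
\end{proof}

\begin{prop}\label{step}
$(\mathrm{C}_J)$ implies $(\mathrm{C}_{J'})$.
\end{prop}

\begin{proof}
We may assume $1\in\Omega_{J'}$ and work inside $J'$, with the lattice
$\Gamma\cap J'$. By Lemmas \ref{dense} and \ref{approx}, $\Omega_J$ is dense
there. It is a union of cosets of $\tilde J$. By $(\mathrm{C}_J)$ and
\eqref{equiv}, $P^J$ is continuous on each coset $g\tilde J$, with a uniform
modulus relative to
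\[
\Sigma(g):=\max\nolimits_{g\tilde J}|P^J| .
\]

Suppose $a\in A^{reg}$, and both $g$ and $ga$ lie in $\Omega_J$. By
\eqref{transverse}, $gJ_0g^{-1}$ is defined over $F$. By Lemma \ref{dense},
$\Omega$ is dense in $gJ_0$. Since $a$ commutes with $J_0$, we can pass to the
limit in \eqref{equiv} and get
\begin{equation}\label{glue}
P^J(ga)=a^{-1}P^J(g).
\end{equation}

Fix $a_0\in A^{reg}$. Let $O_\eps$ be the set of products $jaj'$, with
$j,j'\in\tilde J$ within $\eps$ of $1$ and $a\in A$ within $\eps$ of $a_0$. By
\eqref{transverse}, this is a neighborhood of $a_0$ in $J'$. Suppose $g$ and
$g''=gjaj'\in gO_\eps$ lie in $\Omega_J$. Then so do $gj$ and $gja$, and
\eqref{glue} gives
\begin{equation}\label{compare}
|P^J(g)-a_0P^J(g'')|\leq\varpi'(\eps)\big(\Sigma(g)+\Sigma(g'')\big).
\end{equation}
Here $\varpi'(\eps)\to0$, and $\varpi'$ does not depend on the $F$-structure.

Choose $\eps$ with $\varpi'(\eps)\leq\frac12$. By cocompactness and density,
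some finite union of $\Gamma$-orbits in $\Omega_J$ meets every translate
$gO_\eps$. Take $g''$ in this union, and take $g$ to be a maximum point of
$|P^J|$ on its coset. Then \eqref{compare} gives $\Sigma(g)\leq3\Sigma(g'')$.
So $P^J$ is bounded on $\Omega_J$.

Now let $\eps$ be arbitrarily small. If $g,g'\in\Omega_J$ are close enough in
terms of $\eps$, then $gO_\eps\cap g'O_\eps$ contains a point
$g''\in\Omega_J$. By \eqref{compare},
\[
|P^J(g)-P^J(g')|\leq4\varpi'(\eps)\sup|P^J| .
\]
So $P^J$ extends to $J'$ with a uniform modulus of continuity. The extension
agrees with $P$ at each $g\in\Omega$, by Lemma \ref{approx} and the continuity
of $P$ on $gSZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Propositions \ref{orth} and \ref{step} give $(\mathrm{C}_G)$, which contains
the first assertion. Let $H$ be $SZ$ or the group $H_1$ of \S4. The set
$\Omega\cap\Omega_H$ is nonempty, by Lemma \ref{approx} and the end of \S4.
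Being stable under $\GG(F)$, it is dense in $G$. For $g$ in this set, $\Omega$
is dense in $gH$, so the extension agrees with $P_t$ on $gH$. Hence the
identities of Lemma \ref{deriv}, in integrated form, hold on all of $G$ for
$X\in\fs\oplus\fz$ and for $X\in\fh_1$.

The subalgebra $\fs\oplus\fz$ acts irreducibly on its complement in $\fg$, and
it does not contain $\fh_1$. So the two generate $\fg$. Since $*$ is a Lie
algebra action, the identity $XP_t=P_{X*t}$ of distributions passes to iterated
brackets once $k_0$ is large.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\pr$ be the orthogonal projection onto $\ker f_\gamma$. On functions of
$h_\gamma$-weight $-\nu\leq0$, it is the projection onto the $K_\gamma$-type
$\mathrm{Sym}^\nu$. The following facts are immediate from the representation
theory of $SU(2)$:
\begin{itemize}
\item on $\cA$ in weight at most $0$, the kernel of $\pr$ is the image of
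$e_\gamma$;
\item $e_\gamma$ is injective in negative weight;
\item for $X\in\fg_1$, the operator $\bar X:=\pr X$ satisfies
$\bar X=\bar X\pr$ in negative weight;
\item the operators $\bar X$ commute in weight at most $-2$, since
$[\fg_1,\fg_1]=\CC e_\gamma$.
\end{itemize}

We first recall the Penrose transform (cf.\ \cite{Sa,GW}) in the form that we
need. Identify $\sW\otimes\fg_2$ with $\sW$ as a vector space by means of
$e_\gamma$.

\begin{lem}\label{penrose}
$H^1(\Gamma\backslash D,\cE)$ is isomorphic, as a Hecke module, to the space of
$L$-maps $w:\sW\otimes\fg_2\to\cA$ such that $f_\gamma w=0$ and $\bar Xw=0$ for
all $X\in\fg_1$. The class of $w$ has a Dolbeault representative with
\[
\omega(e_\gamma)=w,\qquad\omega(e_\alpha)=\frac{f_\delta w}{n+1},\qquad
\omega(e_\delta)=-\frac{f_\alpha w}{n+1}.
\]
\end{lem}

\begin{proof}
A Dolbeault cocycle is an $L$-map $\omega:(\fg_1\oplus\fg_2)\otimes\sW\to\cA$
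with
\begin{equation}\label{cocycle}
X\omega(X')-X'\omega(X)=\omega([X,X']).
\end{equation}
The component $w=\omega(e_\gamma)$ has weight $-n$. So each class has a unique
representative with $f_\gamma w=0$. For $X\in\fg_1$, \eqref{cocycle} gives
$e_\gamma\omega(X)=Xw$. This determines $\omega(X)$, and it has a solution
exactly when $\bar Xw=0$. Applying $f_\gamma$ gives
$(n+1)\omega(X)=[f_\gamma,X]w$. For $X,X'\in\fg_1$, the difference of the two
sides of \eqref{cocycle} is then killed by $e_\gamma$ and has weight $-n<0$. So
it vanishes.
\end{proof}

Let $\mu_j$ be the weight of $\mathfrak{sl}_3$ with
\[
\mu_j(h_\alpha)=j-n_\alpha,\qquad\mu_j(h_\delta)=-(n_\delta+2j),\qquad
\mu_j(h_\gamma)=-(n+j).
\]
The vectors of $\sW^+\subset\sM$ are highest weight vectors for
$\mathfrak{sl}_3$, of weight $\mu_0-\gamma$. With roots of square length $2$,
the Casimir element $\mathsf{C}$ of $\mathfrak{sl}_3$ acts on them by
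$\chi=|\mu_0|^2-2$. In weight $\mu$ we have
\[
\mathsf{C}=|\mu|^2-2\mu(h_\gamma)+
2(e_\alpha f_\alpha+e_\delta f_\delta+e_\gamma f_\gamma).
\]
Therefore a function $y$ of weight $\mu_j$ with $\mathsf{C}y=\chi y$ satisfies
\begin{equation}\label{casimir}
\begin{gathered}
\|f_\alpha y\|^2+\|f_\delta y\|^2-\|f_\gamma y\|^2=\tau_j\|y\|^2,\\
\text{where }\ \tau_j:=n+1+j(n_\delta+j+1).
\end{gathered}
\end{equation}

For $u\in\sW^+$ and $m$ large, put
\[
u_m=f_\delta^mu,\qquad P_m=P_{u_m},\qquad N=m+1,\qquad k=N-n_\alpha .
\]
The vector $u_m$ is killed by $e_\alpha$ and has $h_\alpha$-weight $k-2$. On a
test curve, $\mathbf{c}_m(\eta,C)$ is represented by functions $\psi(u)$ of
weight $k$ on $gS$. Up to a constant,
\[
P_m(g)=\int_S\psi(u)(gs)\,s_{11}^{-k}\,ds .
\]
By Schur orthogonality this convolution is a nonzero multiple of the orthogonal
projection $\Pi$ onto $\ker f_\alpha$. So, as $u$ varies, \emph{$P_m|_{gS}$ is
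a fixed nonzero multiple of the harmonic representative of
$\mathbf{c}_m(\eta,C)$.}

\begin{proof}[Proof of Theorem \ref{main}(A)]
Let $\xi\neq0$ correspond to $w$ and $\omega$ as in Lemma \ref{penrose}. Fix
$0\neq u\in\sW^+$, and put $w_j=f_\delta^jw(u)$. This function has weight
$\mu_j$ and is killed by $f_\gamma$. We have $w_0\neq0$ because $\sW$ is
irreducible, and then $w_j\neq0$ by \eqref{parts}.

Locally $\omega=\bar\partial\phi$, and
$e_\alpha f_\delta^m\phi=f_\delta^m\omega(e_\alpha)$ because
$[e_\alpha,f_\delta]=0$. So the coefficients of $\xi$ are represented by
$w_N/(n+1)$. If they vanish on the translates of one curve, the continuous
function $\Pi w_N$ vanishes on a dense subset of $G$. It is therefore enough to
prove that $\Pi w_N\neq0$.

The relation \eqref{cocycle} for $(e_\alpha,e_\delta)$ says that
$\mathsf{C}w_0=\chi w_0$. Put
\[
A_j=\frac{\|f_\alpha w_j\|^2}{\|w_j\|^2},\qquad
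B_j=\frac{\|w_{j+1}\|^2}{\|w_j\|^2}.
\]
By \eqref{casimir}, $A_j+B_j=\tau_j$. Since
$\|w_j\|^2=-\langle w_{j-1},e_\delta w_j\rangle$, the Cauchy--Schwarz
inequality gives $\|e_\delta w_j\|^2\geq B_{j-1}\|w_j\|^2$. With \eqref{parts}
this yields
\[
B_j-B_{j-1}\geq n_\delta+2j=\tau_j-\tau_{j-1}.
\]
Hence $A_N\leq A_0\leq n+1$.

By \eqref{parts}, $e_\alpha$ is bounded below by $\sqrt{k-2}$ in weight $k-2$.
So its adjoint $-f_\alpha$ has the same lower bound on the orthogonal
complement of its kernel in weight $k$. If $\Pi w_N=0$, then $A_N\geq k-2$.
This is impossible once $k>n+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(B)]
Let $\eta$ be a compatible system, and let $m$ be large. By Theorem \ref{cont},
$P_m$ is a $C^2$ function on $G$. Its derivatives can be computed in $\sM[z]$,
modulo the image of $\nabla$.

\emph{Step 1: differential equations.} Put $\kappa_m=-m(n_\delta+m)\neq0$. In
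$\sM$ we have $e_\delta u_m=\kappa_mu_{m-1}$ and
$e_\alpha u_m=e_\gamma u_m=0$. Modulo $\nabla$ we have
$z^if_\alpha u_m\equiv-iz^{i-1}u_m$. Hence
\begin{align*}
f_\alpha*u_m&\equiv0,\qquad e_\delta*u_m=\kappa_mu_{m-1},\\
e_\gamma*u_m&=(e_\gamma-ze_\delta)u_m=-\kappa_mzu_{m-1},\\
e_\alpha*u_{m-1}&=(e_\alpha+zh_\alpha-z^2f_\alpha)u_{m-1}
\equiv(k-1)zu_{m-1}.
\end{align*}
In the same way, the weight of $P_m$ is that of $u_m$ plus $\alpha$, which is
$\mu_N$ on $\mathfrak{sl}_3$. The Casimir elements of $\mathfrak{sl}_3$ and
$\fg$ commute with $f_\alpha$, so they act on $P_m$ by the same scalars as on
$u_m$. Thus $\mathsf{C}P_m=\chi P_m$ and
\begin{equation}\label{relations}
\begin{gathered}
f_\alpha P_m=0,\qquad e_\delta P_m=\kappa_mP_{m-1},\\
(k-1)e_\gamma P_m=-e_\alpha e_\delta P_m .
\end{gathered}
\end{equation}
Using \eqref{relations} for $m+1$, we see that $e_\alpha P_m$ lies in the image
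of $e_\gamma$.

Now let $X\in\fn$, and put $X'=[X,e_\delta]\in\fg_1$ and $X''=[f_\alpha,X]$.
Comparing weights shows that $X$ commutes with $f_\delta$, that $X'$ and $X''$
commute with $f_\alpha$, and that $X''$ commutes with $e_\delta$. Moreover
$[X',f_\delta]=X$ and $[e_\gamma,X'']=X'$. Since $Xu=0$, we get
$Xu_m=X'u_m=0$. Therefore
\[
X'*u_m=0,\qquad X*u_m=-zX''u_m=\kappa_{m+1}^{-1}\,e_\gamma*(X''u_{m+1}).
\]
So $X'P_m=0$, and $XP_m$ lies in the image of $e_\gamma$.

\emph{Step 2: if $\pr P_m=0$, then $P_m=0$.} Suppose $\|P_m\|=1$, and put
$x=\|f_\gamma P_m\|^2$. The function $e_\delta P_m$ is killed by $f_\alpha$ and
has $h_\alpha$-weight $k-1$. So \eqref{parts} and \eqref{relations} give
\[
\|e_\delta P_m\|^2=(k-1)\|e_\gamma P_m\|^2=(k-1)(x+n+N).
\]
Also $\|f_\delta P_m\|^2=\|e_\delta P_m\|^2+n_\delta+2N$. Substituting in
\eqref{casimir}, we find
\[
(k-2)\,x=(n+1)(n_\alpha+1).
\]
But if $\pr P_m=0$, then $P_m$ involves only the $K_\gamma$-types
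$\mathrm{Sym}^\nu$ with $\nu\geq n+N+2$, and so $x\geq n+N+2$. For large $m$
these statements are incompatible.

\emph{Step 3: descent to weight $\mu_0$.} Put $y_N=\pr P_m$. By Step 1 it is
killed by $\fn$, by $\bar e_\alpha$, and by the operators $\bar X'$. As $u$
varies, these functions span a finite-dimensional module for the centralizer of
$h_\alpha$ in $\fg_0$. Being killed by $\fn$ and $f_\gamma$, they are therefore
$K$-finite. They are also eigenfunctions of the Casimir element of $\fg$, and
so are smooth.

Define $y_{j-1}=\bar e_\delta y_j$ for $j=N,\ldots,1$. Then $y_j$ has weight
$\mu_j$, and $\mathsf{C}y_j=\chi y_j$. The barred operators commute, and
$X\bar e_\delta=\bar e_\delta X+\bar X'$. So every $y_j$ is killed by $\fn$, by
$\bar e_\alpha$, and by the $\bar X'$.

Put $\nu=n+j$, and write $e_\delta y_j=\bar e_\delta y_j+e_\gamma y'$. The
vector $y'$ has type $\mathrm{Sym}^{\nu+1}$, and applying $f_\gamma$ gives
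$(\nu+1)y'=-f_\alpha y_j$. Arguing likewise for $e_\alpha$, we obtain
\[
\|e_\delta y_j\|^2=\|\bar e_\delta y_j\|^2+\frac{\|f_\alpha y_j\|^2}{\nu+1},
\qquad
\|e_\alpha y_j\|^2=\frac{\|f_\delta y_j\|^2}{\nu+1}.
\]
Add these, and use \eqref{parts} and \eqref{casimir}. The result is
\begin{equation}\label{norms}
\|\bar e_\delta y_j\|^2=\frac{\nu}{\nu+1}\,j(n_\delta+j)\,\|y_j\|^2
\qquad(0\leq j\leq N).
\end{equation}
Thus $\bar e_\delta y_0=0$, and $y_0=0$ only if $y_N=0$.

\emph{Step 4: the class.} The map $u\mapsto y_0$ sends $\sW^+\otimes\fg_2$ to
$\fn$-invariants, and is equivariant for the centralizer of $h_\alpha$ in
$\fg_0$. So it extends to an $L$-map $w:\sW\otimes\fg_2\to\ker f_\gamma$. The
$L$-map $X\otimes u\mapsto\bar Xw(u)$ vanishes on $e_\delta\otimes\sW^+$. Now
$e_\delta$ is a lowest weight vector of $\fg_1$, and $\sW^+$ contains a highest
weight vector of $\sW$. The tensor product of two such vectors generates
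$\fg_1\otimes\sW$. Hence $\bar Xw=0$ for all $X\in\fg_1$, and $w$ defines a
class $\Theta(\eta)$ by Lemma \ref{penrose}.

The map $\Theta$ is linear. By \eqref{relations}, changing $m$ multiplies it by
a nonzero scalar. So by Step 2 and \eqref{norms}, $\Theta(\eta)=0$ implies that
$P_m=0$ for all large $m$ and all $u$. By part (A), $\Theta$ is injective on
the systems coming from $H^1(\Gamma\backslash D,\cE)$. It therefore induces an
automorphism of this finite-dimensional space.

Given $\eta$, choose $\xi$ with $\Theta(\xi)=\Theta(\eta)$. The periods $P_m$
of $\eta-\xi$ vanish for all large $m$, and so do its coefficients.
\end{proof}

\section{Examples}

\begin{example}
Take $F=\QQ(\sqrt2)$ and the quadratic form
\[
x_1^2+\cdots+x_4^2-\sqrt2\,(y_1^2+\cdots+y_r^2),\qquad r\geq3 .
\]
Then $\Gamma\backslash D$ is a compact non-K\"ahler quotient of the period
domain with Hodge numbers $(2,r,2)$. The Shimura varieties of \S4 are loci
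where the Hodge structure splits, over $F$, into two summands of K3 type.
\end{example}

\begin{example}
Write $\dim D=2d+1$. Then $d=r$ in case (O), and $d=7,10,16,28$ in case (X).
Let $\mathcal{L}$ be the contact line bundle, so that
$K_D=\mathcal{L}^{-d-1}$. For $\cE=\mathcal{L}^{-\ell-1}$ we have $n=2\ell$,
and the maps $w$ of Lemma \ref{penrose} are the quaternionic modular forms of
weight $\ell$. Their infinitesimal character is that of the trivial
representation, shifted by $(\ell-d)\gamma$. They belong to the discrete series
for $\ell\geq d$, and to a limit of discrete series for $\ell=d-1$ \cite{GW}.

For $E_8$, Theorem A thus shows that the Hecke eigenvalues on
$H^1(\Gamma\backslash D,\mathcal{L}^{-28}\otimes\rho)$ are algebraic. Here
$\Gamma\backslash D$ is a non-algebraic manifold of dimension $57$. The
infinitesimal character is singular, and the group has no Shimura variety.
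\end{example}

\begin{example}\label{ex rank two}
Consider Carayol's domain for $SU(2,1)$, and the $G_2$-domain with Hodge
numbers $(2,3,2)$; both appear in \cite[\S8]{KP}. In these two cases every
horizontal subgroup lies in $SZ$. There is then no analogue of $H_1$, and the
argument of \S4 cannot start. This is why the method does not apply in rank
two.
\end{example}

\end{document}
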